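\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[T1]{fontenc}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\theoremstyle{definition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Per}{\mathcal{P}}
\newcommand{\W}{\mathcal{W}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\dR}{\mathrm{dR}}
\newcommand{\Spl}{\mathrm{Spl}}
\newcommand{\Hmot}{\mathcal{H}_{\mathrm{mot}}}
\DeclareMathOperator*{\colim}{colim}

\begin{document}
\title{Scissors congruence $K$-theory of semialgebraic measures}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
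We compute, in all degrees, the scissors congruence $K$-theory of semialgebraic measures on affine space, where a measure may be split into summands and the summands moved by affine maps. After stabilizing the dimension, inverting $\log 2$ and letting the order of differentiability tend to infinity, the answer is the derived algebra of motivic periods tensored with the homology of the stable general linear group. In particular all motivic relations between periods, Stokes' formula included, follow stably from additivity and rational affine substitutions. As applications, we restate Grothendieck's period conjecture as a form of Hilbert's third problem, and Ayoub's conjecture on the motivic Hopf algebra as a description of higher scissors congruence groups.
\end{abstract}
\maketitle

\tableofcontents

\section{Introduction}

Zakharevich \cite{Zak} realized the classical scissors congruence groups as the bottom homotopy groups of spectra, and much is now known about the shape of these spectra. Lehner \cite{Leh} expressed the basic structure theorem through his \emph{spectrum of motives} $\mathcal{M}(D)$ of a distributive lattice $D$, the Moore spectrum of the universal target of a valuation on $D$.

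\begin{theorem}[\cite{Mal}, \cite{BGMMZ}, in the form given in \cite{Leh}]
Let $X$ be a classical geometry, $D(X)$ its lattice of polytopes and $G$ a group of isometries. Then
$$K^{sci}(X,G)\simeq \mathcal{M}(D(X))_{hG}.$$
\end{theorem}

Lehner identifies $\mathcal{M}(D(X))$ with the topological Hochschild homology of a category of sheaves, with the aim of bringing scissors congruence closer to algebraic $K$-theory, and he treats measure spaces by the same method. The deepest expected link between the two subjects involves motives in the sense of algebraic geometry: Goncharov \cite{Gon} conjectured that non-euclidean scissors congruence is governed by mixed Tate motives. See \cite{CZ} for progress on this conjecture, and \cite{KRS} for a description of mixed Tate motives over number fields by the homology of general linear groups. As far as we know, however, no scissors congruence spectrum has been identified with an object from the theory of motives.

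We give such an identification. It is unconditional, holds in all degrees, and involves all motives, not only Tate motives. To obtain it we replace indicator functions of polytopes by semialgebraic densities, and isometries by affine maps. Throughout we fix fields
$$F\subset k\subset \R$$
with $k$ real closed, and \emph{semialgebraic} means semialgebraic and defined over $k$. The cases to keep in mind are $F=k=\R$, and $F=\Q$ with $k$ the field of real algebraic numbers. Write $G_n=F^n\rtimes \GL_n(F)$ for the discrete affine group.

\begin{definition}\label{def:W}
For $r\geq 1$, let $\W^r_n$ be the following category with covering families, in the sense of \cite{BGMMZ}.
\begin{itemize}
\item The objects are the measures $\mu=f\,|dx|$ on $\R^n$ with $f\geq 0$ semialgebraic, compactly supported and of class $C^r$.
\item A morphism $\mu\to\nu$ is an element $g\in G_n$ with $g_*\mu\leq\nu$.
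\item A finite family $\{g_i:\mu_i\to\nu\}$ is a covering if $\sum_i g_{i*}\mu_i=\nu$.
\end{itemize}
The zero measure serves as the basepoint, and has a unique morphism to each object.
\end{definition}

One can picture $\mu$ as the solid under the graph of $f$. Splitting $f$ into two summands then amounts to cutting this solid along a graph and letting the upper piece drop vertically, as in Cavalieri's principle.

Taking the product with a measure on the line raises $n$ by one. We use two such measures: a smoothed version $\psi$ of $|ds|$ on $[1,2]$, and a smoothed version $\lambda$ of $|ds|/s$ on $[1,2]$. They have masses $1$ and $\log 2$. Put
$$K^r=\colim\big(K(\W^r_0)\xrightarrow{\lambda\psi}K(\W^r_2)\xrightarrow{\lambda\psi}K(\W^r_4)\to\cdots\big),\qquad K^\infty_j=\lim_r\ \pi_jK^r .$$

On the motivic side, Ayoub \cite{AyoI} defines the derived algebra of effective periods of $k$ as the Betti realization of the motive which represents algebraic de Rham cohomology. It has a real form $\Per$, which we recall in Section \ref{sec:periods}. After inverting $\pi$ it becomes, up to extension of scalars, the motivic Hopf algebra of $k$. Let $\ell\in\pi_0\Per$ be the formal period of $\int_1^2 ds/s$. Our main theorem is the following.

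\begin{theorem}[See Theorem \ref{thm:main}]\label{thm:intro}
There are maps of spectra
$$K^r\longrightarrow \Per[\ell^{-1}]\otimes\Sigma^\infty_+B\GL(F)$$
which induce, for every $j$, an isomorphism from the pro-group $\{\pi_jK^r\}_r$ to the $j$-th homotopy group of the target. In particular
$$K^\infty_j\;\cong\bigoplus_{a+b=j}\pi_a\Per[\ell^{-1}]\otimes_\Q H_b(\GL(F);\Q).$$
\end{theorem}

The second factor is the free graded commutative algebra on the rational algebraic $K$-groups of $F$ in positive degrees. Thus these higher scissors congruence groups are built from motives and algebraic $K$-theory, and from nothing else.

Differential forms of all degrees enter the definition of $\Per$, while $K^r$ only sees forms of top degree. The result which closes this gap says that the lower forms are invisible to the homology of the affine group. Let $M^r_n$ be the group of compactly supported semialgebraic densities of class $C^r$ on $\R^n$, and let $V_n=F^n$.

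\begin{theorem}[See Theorem \ref{thm:vanishing}]
For $R\geq 2r+2$, multiplication by $\lambda$ induces the zero map
$$H_*(G_n;M^R_n\otimes_\Q V_n)\longrightarrow H_*(G_{n+1};M^r_{n+1}\otimes_\Q V_{n+1}).$$
\end{theorem}

Without the densities, vanishing theorems of this kind go back to Betley \cite{Bet}, and they can be proved with the shears $(x,s)\mapsto(x+sv,s)$. No non-zero compactly supported density is invariant under these shears. The new ingredient is that the divergent density $f(x)\,|dx\,ds|/s$ on $s>0$ is invariant, near $s=0$, up to terms of positive weight for the dilation $s\mapsto 2s$. Cutting it off at large $s$ leaves a Frullani integral, and this is where $\log 2$ comes from.

\begin{remark}
Theorem \ref{thm:intro} has three limitations. It concerns measures and affine maps, and does not prove Goncharov's conjecture for polytopes. We do not know whether $\ell$ has to be inverted. Finally, we do not compute $K^r$ for a fixed $r$, and for discontinuous densities we only obtain a direct summand (Corollary \ref{cor:bounded}).
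\end{remark}

\subsection{Motivation}

Theorem \ref{thm:intro} translates two central conjectures on motives into questions about cutting and pasting.

\begin{example}
Kontsevich and Zagier \cite{KZ} conjecture that all relations between periods follow from additivity, algebraic changes of variables and Stokes' formula. Ayoub \cite{AyoII} formulated a version in which changes of variables are dispensed with. In the opposite direction, Cresson and Viu-Sos \cite{CV} proposed a version without Stokes' formula, phrased in terms of volume preserving semialgebraic maps and modelled on Hilbert's third problem. In degree zero and for $F=\Q$, Theorem \ref{thm:intro} removes Stokes' formula \emph{and} all non-linear changes of variables at once, at the price of multiplying by powers of $\log 2$. See Section \ref{sec:hilbert}.
\end{example}

\begin{example}
Ayoub conjectures that the motivic Hopf algebra has homology only in degree zero \cite[\S 2.4]{AyoI}. This is one of the main steps in his approach to the abelian category of mixed motives. We show in Section \ref{sec:higher} that it holds if and only if, after inverting $\pi$, all higher scissors congruence classes are detected in the homology of $\GL(F)$.
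\end{example}

\section{Semialgebraic measures and stabilization}

Unadorned tensor products are taken over $\Q$, and complexes of $\Q$-vector spaces are identified with rational spectra. We identify an element of $M^r_n$ with a function $f$, on which $g\in G_n$ acts by $gf=|\det g|^{-1}f\circ g^{-1}$. The external product is written $\boxtimes$.

\begin{lemma}\label{lem:K}
There is an equivalence $K(\W^r_n)\simeq C_*(G_n;M^r_n)$, compatible with the inclusions in $r$ and with taking the product with a fixed measure.
\end{lemma}

\begin{proof}
The category $\W^r_n$ is the homotopy orbit category for the action of $G_n$ on the positive cone of $M^r_n$, in which the coverings are the decompositions into finite sums. Since $K$-theory commutes with homotopy orbits \cite[Theorem 1.1]{BGMMZ}, it suffices to treat this cone. The components of its category of covers are indexed by the total sum $\nu$ of a tuple, and each has a terminal object: the one-term tuple $(\nu)$, or the empty tuple if $\nu=0$. Hence the $K$-theory of the cone is the group completion of a discrete commutative monoid. This is $M^r_n$, as every density becomes non-negative after adding a large bump function.
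\end{proof}

For each $r$ choose a non-increasing function $\chi:\R\to[0,1]$ of class $C^{r+1}$ which is $1$ for $s\leq1$, is $0$ for $s\geq 2$, and is a polynomial with rational coefficients on $[1,2]$. Define the non-negative functions
$$\psi(s)=-\chi'(s),\qquad \kappa(s)=\chi(s/2)-\chi(s),\qquad \lambda(s)=\kappa(s)/s .$$
They lie in $M^r_1$. Let $A$ be the affine group of the line over $\Q$, let $\delta\in A$ be the dilation $s\mapsto 2s$, and let $\Q\partial_s$ be the representation of $A$ on constant vector fields, so that $\delta\partial_s=2\partial_s$.

\begin{lemma}\label{lem:spline}
The classes of $\psi$ and $\lambda$ in $H_0(A;M^r_1)$ do not depend on $\chi$. The class of $\kappa\otimes\partial_s$ in $H_0(A;M^r_1\otimes\Q\partial_s)$ is zero.
\end{lemma}

\begin{proof}
Two choices of $\chi$ differ by $s\,u(s)$ with $u\in M^r_1$, and then the two versions of $\lambda$ differ by $(\delta-1)u$.

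Let $\Spl\subset M^r_1$ consist of the piecewise polynomials with rational coefficients and rational break points. Let $\Spl_+$ be the $\Q$-span of the truncated powers $(s-a)_+^m$ with $a\in\Q$ and $m>r$. As a module for the translation group $\Q$, it is free on the $s_+^m$. Taking the germ at $+\infty$ gives an exact sequence $0\to\Spl\to\Spl_+\to\Q[s]\to0$, and hence an exact sequence
$$H_1(\Q;\Q[s])\to H_0(\Q;\Spl)\to\bigoplus_{m>r}\Q\, s_+^m .$$
The left term has dimension at most one, because a non-zero translation fixes only the constant polynomials. On the right, $\delta$ has the eigenvalues $2^{-m-1}$. The integral is a non-zero $\delta$-invariant functional on the middle term. So the left term injects, has dimension one, and $\delta$ acts trivially on it. It follows that the integral identifies $H_0(A;\Spl)$ with $\Q$, which proves the claim about $\psi$. After twisting by $\Q\partial_s$ the eigenvalues of $\delta$ are among $2$ and the $2^{-m}$, so that $H_0(A;\Spl\otimes\Q\partial_s)=0$.
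\end{proof}

\begin{definition}
A \emph{system} is a family of non-negatively graded chain complexes $X^r_n$ of $\Q[G_n]$-modules, with equivariant maps $X^{r+1}_n\to X^r_n$ and compatible $(G_n\times G_1)$-equivariant products $X^r_n\otimes M^r_1\to X^r_{n+1}$. Its \emph{stable homology} is
$$H^{st}_j(X^r)=\colim_N H_j(G_{2N};X^r_{2N}),$$
where each transition map is multiplication by $\lambda$ followed by multiplication by $\psi$.
\end{definition}

As $G_1$ centralizes $G_n$ in $G_{n+1}$, the effect on homology of multiplication by $u\in M^r_1$ depends only on the class of $u$ in the coinvariants. By Lemma \ref{lem:spline}, stable homology is therefore independent of $\chi$ and forms a tower in $r$. We call $X$ \emph{negligible} if the tower $\{H^{st}_j(X^r)\}_r$ is pro-zero for each $j$. Short exact sequences of systems give long exact sequences of towers. In particular, a system is negligible if its term in each degree is negligible. Note that $\pi_jK^r=H^{st}_j(M^r)$ by Lemma \ref{lem:K}.

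\section{The ring spectrum of periods}\label{sec:periods}

\subsection{The Betti realization of de Rham cohomology}

For a compact semialgebraic set $T$, let $C(T)$ be the $k$-algebra of continuous semialgebraic functions $T\to\R$. Maps between such sets are understood to be continuous and semialgebraic. If $\mathcal F$ is a presheaf on this category with values in $D(\Q)$, write $|\mathcal F|$ for the geometric realization of $\mathcal F(\Delta^\bullet)$. For a $k$-algebra $B'$ put
$$\dR(B')=\colim_{B\to B'}\Omega^\bullet_{B/k},$$
the homotopy colimit over all smooth $k$-algebras $B$ mapping to $B'$. This functor preserves filtered colimits and is the usual de Rham complex on smooth algebras.

\begin{definition}
The \emph{ring spectrum of real periods} is $\Per=|\dR(C(-))|$.
\end{definition}

The Betti realization $\mathrm{Bti}^*$ of effective motives is induced by the colimit preserving functor on presheaves on smooth affine $k$-schemes which sends $\Q[X]$ to $C_*(X(\C);\Q)$, see \cite{AyoI}, \cite{CG}. Ayoub's derived algebra of effective periods is $\mathrm{Bti}^*(\Omega^\bullet_{-/k})$.

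\begin{lemma}\label{lem:betti}
There is an equivalence $\Per\otimes_kk(i)\simeq \mathrm{Bti}^*(\Omega^\bullet_{-/k})$.
\end{lemma}

\begin{proof}
Given a presheaf on smooth affine schemes, left Kan extend it to all $k$-algebras, evaluate it on $C(\Delta^\bullet)\otimes_kk(i)$ and realize. This functor preserves colimits and sends $\Q[X]$ to the semialgebraic singular chains of $X(\C)$, which compute singular homology \cite{EW}. So it is $\mathrm{Bti}^*$. It remains to see that $\dR(B'\otimes_kk(i))\simeq\dR(B')\otimes_kk(i)$. This holds because the functor $B\mapsto B\otimes_kk(i)$ between the index categories has a left adjoint, given by Weil restriction, and is therefore cofinal.
\end{proof}

\subsection{Semialgebraic forms}

We need a concrete model for $\Per$. A K\"ahler form $\sum g_0\,dg_1\cdots dg_q$ of the $k$-algebra $C(T)$ restricts to a Nash form on a dense open subset of each Nash submanifold contained in $T$. Call it \emph{null} if all these restrictions vanish, and let $\Omega^q(T)$ be the quotient by the null forms. This is a version of the minimal forms of Kontsevich and Soibelman, see \cite{HLTV}.

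On a dense open subset of a Nash manifold, a semialgebraic map is locally a submersion onto a Nash manifold. Hence pullbacks of null forms are null, and $\Omega^\bullet$ is a presheaf of commutative differential graded algebras. A form which vanishes on each member of a finite closed semialgebraic cover is zero. Ordinary semialgebraic forms of class $C^1$ on a cube embed into $\Omega^\bullet$ of the cube, compatibly with $d$ and with pullback along differentiable maps.

Call a presheaf of vector spaces \emph{locally zero} if each of its sections is killed by pullback along some surjection $T'\to T$.

\begin{lemma}\label{lem:descent}
If all homology presheaves of $\mathcal F$ are locally zero, then $|\mathcal F|\simeq0$.
\end{lemma}

\begin{proof}
Since $\mathcal F$ is the colimit of its bounded below truncations, we may assume that it is concentrated in degree zero. For a surjection $T'\to T$, let $Q(T'/T)$ be the cokernel of the induced map of linearized representable presheaves. It is locally zero. Its realization is the cone of the map from the semialgebraic singular chains of the \v{C}ech nerve of $T'\to T$ to those of $T$. This cone is acyclic by cohomological descent for proper surjections \cite[\S 5.3]{Del}.

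Every locally zero $\mathcal F$ is a quotient of a sum of presheaves $Q(T'/T)$, and the kernel $\mathcal F'$ is again locally zero. Thus $\pi_0|\mathcal F|=0$ and $\pi_{j+1}|\mathcal F|\cong\pi_j|\mathcal F'|$, and we conclude by induction on $j$.
\end{proof}

\begin{lemma}\label{lem:resolution}
Let $T$ be a compact semialgebraic set.
\begin{enumerate}
\item Every finitely generated subalgebra of $C(T)$ lies in a smooth subalgebra of $C(T')$ for some surjection $T'\to T$.
\item If $B\subset C(T)$ is a smooth subalgebra, then $\Omega^\bullet_{B/k}\to\Omega^\bullet(T)$ is injective.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Let $Y$ be an affine $k$-variety and let $Z\subset Y(\R)$ be compact and semialgebraic. We claim that there are a map $X\to Y$ with $X$ smooth and affine, and a compact semialgebraic $Z'\subset X(\R)$ which is Zariski dense in $X$ and maps onto $Z$.

We induct on $\dim Z$, and may assume that $Z$ is Zariski dense in $Y$. Let $\widetilde Y\to Y$ be a projective resolution of singularities, which is an isomorphism over a dense open $Y^\circ$. Write the preimage of $Z$ in $\widetilde Y(\R)$ as a finite union of compact semialgebraic pieces, each contained in a connected affine open. Keep the pieces which are Zariski dense in their affine open. The images of the remaining pieces, together with $Z\setminus Y^\circ$, form a compact subset of $Z$ of smaller dimension, to which the inductive hypothesis applies. Taking disjoint unions proves the claim.

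Now let $Y$ be the spectrum of the given subalgebra and $Z$ the image of $T$, and put $T'=T\times_ZZ'$. Then $\mathcal O(X)$ embeds in $C(T')$.

(2) The image of $T$ is Zariski dense in $\operatorname{Spec}B$, so it contains a non-empty open set of real points of each component. After shrinking these open sets, the map from $T$ has Nash sections over them. A form which is null on $T$ vanishes on these open sets, and is therefore zero.
\end{proof}

\begin{proposition}\label{prop:model}
The natural map $\Per\to|\Omega^\bullet|$ is an equivalence.
\end{proposition}

\begin{proof}
By Lemma \ref{lem:descent}, it is enough to show that $\dR(C(-))\to\Omega^\bullet$ has locally zero kernel and cokernel on cohomology. We use Lemma \ref{lem:resolution} and pull back along surjections without further mention. A closed element of $\Omega^\bullet(T)$ comes from $\Omega^\bullet_{B/k}=\dR(B)$ for a smooth subalgebra $B$, and it is closed there by injectivity. This treats the cokernel. A class in $\dR(C(T))$ comes from a finitely generated subalgebra, hence from a closed form $\omega\in\Omega^\bullet_{B/k}$ with $B$ smooth. If $\omega=d\eta$ in $\Omega^\bullet(T)$, enlarge $B$ until $\eta\in\Omega^\bullet_{B/k}$. Then $\omega=d\eta$ holds in $\Omega^\bullet_{B/k}$, so the class is zero.
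\end{proof}

From now on $\Per$ denotes the direct sum total complex of $\Omega^\bullet(\Delta^\bullet)$, with $\Omega^q(\Delta^p)$ in degree $p-q$ and with the shuffle product. For semialgebraic singular chains there is a natural chain map
$$\langle-,-\rangle: C_*(T)\otimes\Omega^\bullet(T)\to\Per,\qquad\langle\sigma,\eta\rangle=\sigma^*\eta .$$
It takes external products to products. If $\eta$ vanishes on $T_0\subset T$, then $\langle-,\eta\rangle$ is defined on chains relative to $T_0$. We think of $\langle\sigma,\eta\rangle$ as the formal integral of $\eta$ over $\sigma$, and the chain map property as Stokes' formula. Put
$$\ell=\langle[1,2],ds/s\rangle,\qquad \pi=\tfrac12\langle S^1,x\,dy-y\,dx\rangle .$$

Let $Z^q\subset\Omega^q$ be the closed forms and $\Per_{\leq q}=|\Omega^0\to\cdots\to\Omega^{q-1}\to Z^q|$, so that $\Per=\colim_q\Per_{\leq q}$. Each $\Omega^a(\Delta^\bullet)$ is a module over the simplicial ring $C(\Delta^\bullet)$, in which $1$ is a boundary. Hence $|\Omega^a|\simeq 0$, and as in Sullivan's theory of polynomial forms \cite{Sul} we obtain
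\begin{equation}\label{eq:closed}
\pi_j\Per_{\leq q}\cong\pi_{q+j}\,Z^q(\Delta^\bullet).
\end{equation}

\subsection{The Stokes complex}

\begin{definition}
Let $\Omega_{c,r}^\bullet(\R^n)$ be the complex of compactly supported semialgebraic forms $\eta$ such that $\eta$ and $d\eta$ are of class $C^r$. Let $o_n$ be the orientation character of $G_n$. The \emph{Stokes complex} is
$$\mathcal S^r_n=o_n[n]\otimes\Omega^\bullet_{c,r}(\R^n).$$
\end{definition}

These complexes form a system. The term $\mathcal S^r_{n,j}$ in degree $j$ consists of twisted $(n-j)$-forms. Contracting polyvectors with $|dx|$, we have $\mathcal S^r_{n,0}=M^r_n$ and
\begin{equation}\label{eq:sandwich}
M^{r+1}_n\otimes_F\Lambda^j_FV_n\ \subset\ \mathcal S^r_{n,j}\ \subset\ M^r_n\otimes_F\Lambda^j_FV_n .
\end{equation}

The group $G_n$ acts on the compact semialgebraic set $S^n=\R^n\cup\{\infty\}$. Cutting off the coordinate functions near $\infty$ shows that $\Omega^\bullet_{c,r}(\R^n)\subset\Omega^\bullet(S^n)$. Since $C_*(S^n,\infty)\simeq o_n[n]$ equivariantly, formal integration gives a map
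$$\tau_n:\mathcal S^r_n\to\Per$$
in the derived category of $\Q[G_n]$, with the \emph{trivial} action on $\Per$. We call it the \emph{trace}. We choose signs so that the identifications $\mathcal S^r_{n,0}=M^r_n$ respect products. Then for $u\in M^r_m$ we have
$$\tau_{n+m}\circ(-\boxtimes u)=\tau_n(-)\cdot\tau_m(u)$$
in the derived category of $\Q[G_n]$. Indeed, the cross product with a fixed fundamental cycle of $S^m$ is a $G_n$-equivariant quasi-isomorphism $C_*(S^n,\infty)[m]\to C_*(S^{n+m},\infty)$.

Stokes' formula for $\chi$ shows that $\tau_1(\psi)=1$, already in $\pi_0\Per_{\leq1}$. By naturality under dilation,
$$\tau_1(\lambda)=\langle[\tfrac12,2],\chi\,ds/s\rangle-\langle[1,2],\chi\,ds/s\rangle=\langle[\tfrac12,1],ds/s\rangle=\ell .$$

We will show that the trace is stably a quasi-isomorphism. This is an analogue, for compactly supported real forms, of Ayoub's description of periods by forms on polydiscs \cite[\S2.3]{AyoI}. To smooth forms we use the following theorem, which extends a result of Ohmoto and Shiota \cite{OS}.

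\begin{theorem}[Paw{\l}ucki \cite{Paw}]\label{thm:paw}
Let $T\subset\R^n$ be compact and semialgebraic, $g:T\to\R^m$ a continuous semialgebraic map, $\mathcal E$ a finite family of semialgebraic subsets of $T$, and $p\geq1$. There are a finite simplicial complex $L$ in $\R^n$ and a semialgebraic homeomorphism $h:|L|\to T$ such that $h$ and $gh$ extend to semialgebraic $C^p$ maps near $|L|$, and each $h^{-1}(E)$ with $E\in\mathcal E$ is a union of open simplices.
\end{theorem}

\begin{lemma}\label{lem:smooth}
Let $B\subset\R^n$ be a compact box, $\eta\in\Omega^q(B)$, and $\mathcal E$ a finite family of closed semialgebraic subsets of $B$. There is a semialgebraic map $H:B\to B$ of class $C^{r+1}$ such that $H^*\eta$ is an ordinary form of class $C^r$, and $H$ is homotopic to the identity through maps sending each $E\in\mathcal E$ into itself.
\end{lemma}

\begin{proof}
Apply Theorem \ref{thm:paw} with $p=r+1$ to the tuple $g$ of functions occurring in $\eta$. Choose a semialgebraic $C^p$ partition of unity $(\rho_v)$ subordinate to the images under $h$ of the open stars of the vertices $v$ of $L$. Put $\varphi(x)=\sum_v\rho_v(x)v$. This point lies in the smallest closed simplex containing $h^{-1}(x)$. Since each $h^{-1}(E)$ is a subcomplex, the linear homotopy from $h^{-1}$ to $\varphi$ keeps $E$ inside $h^{-1}(E)$. Take $H=h\varphi$. Both $H$ and $gH$ are of class $C^p$.
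\end{proof}

\begin{proposition}\label{prop:stokes}
Let $r\geq1$.
\begin{enumerate}
\item Every element of $\pi_j\Per$ is the trace of a cycle in $\mathcal S^r_{n,j}$ for some $n$.
\item If a cycle $\eta\in\mathcal S^r_{n,j}$ has trace zero in $\pi_j\Per$, then $\eta\boxtimes\psi^{\boxtimes m}$ is a boundary for some $m$.
\end{enumerate}
\end{proposition}

\begin{proof}
(1) By \eqref{eq:closed}, the element is represented by a closed $q$-form $\eta$ on a simplex $\Delta\subset\R^n$ which vanishes on $\partial\Delta$, where $q$ is large and $n=q+j$. Let $B$ be a box with $\Delta$ in its interior, and let $\rho:B\to\Delta$ be the nearest point retraction. Then $\rho^*\eta$ vanishes on $E=B\setminus\operatorname{int}\Delta$. Apply Lemma \ref{lem:smooth} to $\rho^*\eta$ and $\mathcal E=\{E\}$. The form $H^*\rho^*\eta$ is closed, of class $C^r$ and zero on $E$, so it extends by zero to a cycle of $\mathcal S^r_n$. As $\rho H:(B,E)\to(\Delta,\partial\Delta)$ has degree one, the trace of this cycle is the given element up to sign.

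(2) With $q=n-j$, the trace of $\eta$ is already defined in $\pi_j\Per_{\leq q}$. Replacing $\eta$ by $\eta\boxtimes\psi$ replaces this class by its image in $\pi_j\Per_{\leq q+1}$. So we may assume that it vanishes in $\pi_j\Per_{\leq q}$, and that $n\geq 1$.

Let $\sigma\subset\R^n$ be a simplex with the support of $\eta$ in its interior. Let $\Delta\subset\R^n\times\R$ be a simplex with base $\sigma\times\{5\}$ and apex at height $t=6$ above an interior point of $\sigma$. By \eqref{eq:closed} there is a closed form $\Theta\in\Omega^q(\Delta)$ which restricts to $\eta$ on the base and to zero on the other facets.

Choose a box $B=B'\times[0,7]$ with $\Delta$ in its interior, and let $\rho:B\to\Delta$ be the nearest point retraction. On $E_0=B\cap\{t\leq5\}$ we have $\rho^*\Theta=\mathrm{pr}^*\eta$, where $\mathrm{pr}$ is the projection to $\R^n$. Moreover, $\rho^*\Theta$ vanishes on thin closed slabs $E_1,\dots,E_{2n+1}$ along the side and top facets of $B$. Apply Lemma \ref{lem:smooth} to $\rho^*\Theta$ and these sets, and put
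$$H'(x,t)=\chi(t-2)\cdot(x,t)+(1-\chi(t-2))\cdot H(x,t).$$
The sets $B$ and $E_i$ are convex, so $H'$ maps each of them into itself.

Consider the closed form $\Theta'=H'^*\rho^*\Theta$. For $t<5$ it equals $(\mathrm{pr}\circ H')^*\eta$, and for $t>4$ it equals $H^*\rho^*\Theta$. So it is of class $C^r$. It vanishes on the slabs, and equals $\mathrm{pr}^*\eta$ for $t\leq3$. Hence $(1-\chi(t))\Theta'$ extends by zero to a compactly supported form of class $C^r$ on $\R^{n+1}$, with differential $\psi(t)\,dt\wedge\mathrm{pr}^*\eta$.
\end{proof}

\begin{corollary}\label{cor:stokes}
For every $r\geq 1$, the maps $\ell^{-N}\tau_{2N}$ induce isomorphisms
$$H^{st}_j(\mathcal S^r)\cong\pi_j\big(\Per[\ell^{-1}]\otimes C_*(\GL(F);\Q)\big).$$
\end{corollary}

\begin{proof}
We first show that $\colim_NH_j(\mathcal S^r_{2N})\to\pi_j\Per[\ell^{-1}]$ is bijective. If $x=\tau_n(\eta)$, then for large $N$ the cycle $\eta\boxtimes\lambda^{\boxtimes(N-a)}\boxtimes\psi^{\boxtimes(N+a-n)}$ maps to $\ell^{-a}x$. With Proposition \ref{prop:stokes}(1) this gives surjectivity. If $\ell^a\tau_{2N}(\eta)=0$, then some $\eta\boxtimes\lambda^{\boxtimes a}\boxtimes\psi^{\boxtimes m}$ is a boundary by Proposition \ref{prop:stokes}(2). Multiplying by further factors and permuting coordinates, we see that $\eta$ dies in the colimit.

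Thus the homology groups of the cones of $\ell^{-N}\tau_{2N}:\mathcal S^r_{2N}\to\Per[\ell^{-1}]$ have colimit zero. These cones are connective, since $\Per$ is connective by Proposition \ref{prop:stokes}(1). Group homology commutes with filtered colimits, so the hyperhomology spectral sequences give
$$H^{st}_*(\mathcal S^r)\cong\colim_NH_*(G_{2N};\Per[\ell^{-1}]).$$
Finally $H_*(G_n;\Q)=H_*(\GL_n(F);\Q)$, because the central element $2\in\GL_n(F)$ acts on $H_a(F^n;\Q)$ by $2^a$.
\end{proof}

\section{Shears, dilations and a vanishing theorem}

Fix $i\geq0$ and write $Y_n=\Lambda^i_FV_n$.

\begin{theorem}\label{thm:vanishing}
For $R\geq2r+2$, multiplication by $\lambda$ induces the zero map
$$H_*(G_n;M^R_n\otimes V_n\otimes Y_n)\longrightarrow H_*(G_{n+1};M^r_{n+1}\otimes V_{n+1}\otimes Y_{n+1}).$$
\end{theorem}

The proof requires some preparation. Write $V=V_n$, and use coordinates $(x,s)$ on $\R^n\times\R$. Consider the elements
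$$u_v(x,s)=(x+sv,s)\quad(v\in V),\qquad\delta(x,s)=(x,2s)$$
of $G_{n+1}$. They satisfy $\delta u_v\delta^{-1}=u_{v/2}$. Put
$$U=\{u_v\mid v\in V\},\qquad N=U\rtimes\langle\delta\rangle,\qquad\Gamma=N\rtimes G_n\subset G_{n+1}.$$
Note that $\delta$ commutes with $G_n$. We say that a vector has \emph{weight} $w$ if $\delta$ multiplies it by $2^{-w}$. Thus the density $f(x)s^{b-1}$ has weight $b$, the vector $\partial_s$ has weight $-1$, and $H_a(U;\Q)=\Lambda^a_\Q U$ has weight $a$.

\subsection{Principal parts}

Define the module of principal parts along $s=0$ as
$$\Pi=\bigoplus_{b=0}^{r+1}M^{R-b}_n\,s^{b-1}.$$
The group $G_n$ acts on the coefficients, the summand indexed by $b$ has weight $b$, and $U$ acts by truncated Taylor expansion:
$$u_v(fs^{b-1})=\sum_{c=0}^{r+1-b}\frac{(-1)^c}{c!}(\partial_v^cf)\,s^{b+c-1}.$$
This defines an action of $\Gamma$. Let $\theta(s)$ be equal to $\chi(s)$ for $s>0$ and to $0$ for $s<0$. For $p\in\Pi$ we regard $\theta p$ as a possibly non-integrable density on $\R^{n+1}$, defined away from $s=0$.

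\begin{lemma}\label{lem:extension}
The space of densities $\widetilde M=M^r_{n+1}+\theta\Pi$ is stable under $\Gamma$, and $\theta p\mapsto p$ defines an exact sequence of $\Gamma$-modules
$$0\to M^r_{n+1}\to\widetilde M\to\Pi\to0 .$$
\end{lemma}

\begin{proof}
Only the powers $s^{-1},\dots,s^r$ occur in $p$, so $\theta p$ is of class $C^r$ across $s=0$ only if $p=0$. Hence the sum is direct. It remains to check that $\gamma(\theta p)-\theta\,\gamma p\in M^r_{n+1}$ for $\gamma$ in a generating set of $\Gamma$.

For $\gamma\in G_n$ the difference is zero. For $\gamma=\delta^{\pm1}$ it is $\gamma p$ times a function of $s$ which is of class $C^r$ and has compact support in $s>0$. For $\gamma=u_v$ and $p=fs^{b-1}$, it is $\theta s^{b-1}$ times the remainder of the Taylor expansion of $f(x-sv)$ in $s$ to order $m=r+1-b$. This remainder is semialgebraic, and it equals $s^{m+1}h(x,s)$ with
$$h(x,s)=\frac{(-1)^{m+1}}{m!}\int_0^1(1-t)^m(\partial_v^{m+1}f)(x-tsv)\,dt .$$
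The function $h$ is of class $C^{R-r-2}$, hence of class $C^r$. So the difference is $\theta(s)s^{r+1}h(x,s)$, which is of class $C^r$ and has compact support.
\end{proof}

\subsection{An acyclic module}

Let $W=V\oplus\Q\partial_s\subset V_{n+1}$. This is a $\Gamma$-submodule, with $u_v\partial_s=\partial_s+v$. The module $\Pi\otimes W$ is graded by weight, and each $u_v-1$ strictly raises weights. So the part $E^+$ of positive weight is a $\Gamma$-submodule. Define $\iota:M^R_n\otimes W\to\Pi\otimes W$ by
$$\iota(f\otimes\partial_s)=fs^{-1}\otimes\partial_s,\qquad\iota(f\otimes v)=fs^{-1}\otimes v-\partial_vf\otimes\partial_s ,$$
and let $E=E^+\oplus\operatorname{im}\iota$.

\begin{lemma}\label{lem:acyclic}
The subspace $E$ is a $\Gamma$-submodule of $\Pi\otimes W$, and $H_*(N;E)=0$.
\end{lemma}

\begin{proof}
Let $N$ act trivially on $M^R_n$. The map $\iota$ is injective and commutes with $G_n$ and $\delta$. Modulo $E^+$ it also commutes with $U$. Indeed, elements of weight zero are $U$-invariant modulo $E^+$, and
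$$u_v(fs^{-1}\otimes\partial_s)=(fs^{-1}-\partial_vf+\cdots)\otimes(\partial_s+v)\equiv\iota\big(f\otimes(\partial_s+v)\big).$$
So $E$ is a submodule, and $E/E^+\cong M^R_n\otimes W$.

It now suffices to show that $\delta-1$ is invertible on $H_*(U;E^+)$ and on $H_*(U;W)$. The module $E^+$ has a finite filtration whose quotients are trivial $U$-modules of weights $w>0$. The homology of such a quotient in degree $a$ has weight $a+w>0$, which settles the first case.

For the second, use the long exact sequence of $0\to V\to W\to\Q\partial_s\to0$. The group $H_a(U;V)$ has weight $a$, and $H_a(U;\Q\partial_s)$ has weight $a-1$. The only terms of weight zero are $H_1(U;\Q\partial_s)=U$ and $H_0(U;V)=V$. The connecting map between them is $u_v\mapsto\pm v$, which is an isomorphism.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:vanishing}]
Let $X=M^R_n\otimes V\otimes Y_n$, with $\delta$ acting trivially, and let $z\in H_j(G_n;X)$. Consider the $(G_n\times\langle\delta\rangle)$-equivariant map
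$$\alpha:X\xrightarrow{\ \iota\otimes1\ }E\otimes Y_n\longrightarrow\Pi\otimes V_{n+1}\otimes Y_{n+1}.$$
The second arrow is $\Gamma$-equivariant, with $N$ acting trivially on $Y_n\subset Y_{n+1}$. By Lemma \ref{lem:acyclic} and the Hochschild--Serre spectral sequence, $H_*(\Gamma;E\otimes Y_n)=0$. So $\alpha$ sends the class $z\times[\delta]\in H_{j+1}(G_n\times\langle\delta\rangle;X)$ to zero in $H_{j+1}(\Gamma;\Pi\otimes V_{n+1}\otimes Y_{n+1})$.

Now apply the connecting map of the sequence in Lemma \ref{lem:extension}, tensored with $V_{n+1}\otimes Y_{n+1}$. The chains of $G_n\times\langle\delta\rangle$ are the cone of $\delta-1$ on the chains of $G_n$, and $\theta\alpha$ is a $G_n$-equivariant lift of $\alpha$. Hence, up to sign, the connecting map sends $\alpha_*(z\times[\delta])$ to the image of $z$ under $(\delta-1)\circ\theta\alpha$. As $\alpha$ takes values of weight zero, this map is $\kappa\alpha$, that is,
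$$f\otimes v\otimes y\ \longmapsto\ (f\boxtimes\lambda)\otimes v\otimes y\ -\ (\partial_vf\boxtimes\kappa)\otimes\partial_s\otimes y .$$
We conclude that it sends $z$ to zero in the homology of $\Gamma$, and so also in the homology of $G_{n+1}$.

The second summand sends $z$ to the external product of a class in $H_j(G_n;M^r_n\otimes Y_n)$ with the class of $\kappa\otimes\partial_s$ in $H_0(A;M^r_1\otimes\Q\partial_s)$. This product vanishes by Lemma \ref{lem:spline}. So the first summand, which is multiplication by $\lambda$, sends $z$ to zero as well.
\end{proof}

\begin{corollary}\label{cor:negligible}
The system $\mathcal S/M$, the quotient of the Stokes complex by its term in degree zero, is negligible.
\end{corollary}

\begin{proof}
Let $j\geq1$ and $Y_n=\Lambda^{j-1}_FV_n$. By Theorem \ref{thm:vanishing}, the system $M^r_n\otimes V_n\otimes Y_n$ is negligible. The bar construction for the $\Q$-algebra $F$, applied twice, resolves $M^r_n\otimes_FV_n\otimes_FY_n$ by the systems
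$$M^r_n\otimes F^{\otimes a}\otimes V_n\otimes F^{\otimes b}\otimes Y_n .$$
Each of these is a direct sum of copies of $M^r_n\otimes V_n\otimes Y_n$. So $M^r_n\otimes_FV_n\otimes_FY_n$ is negligible, and so is its direct summand $M^r_n\otimes_F\Lambda^j_FV_n$.

By \eqref{eq:sandwich}, for $R>r$ the inclusion $\mathcal S^R_{n,j}\to\mathcal S^r_{n,j}$ factors through $M^R_n\otimes_F\Lambda^j_FV_n\to M^{r+1}_n\otimes_F\Lambda^j_FV_n$. Hence every term of $\mathcal S/M$ is negligible.
\end{proof}

\section{Scissors congruence $K$-theory of semialgebraic measures}

The main theorem follows by combining the last two sections.

\begin{theorem}\label{thm:main}
The traces induce maps of spectra
$$\tau:K^r\to\Per[\ell^{-1}]\otimes\Sigma^\infty_+B\GL(F),$$
compatible in $r$ on homotopy groups, with the following properties.
\begin{enumerate}
\item For all $r$ and $j$, the map $\pi_j(\tau)$ is surjective.
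\item For all $r$ and $j$, there is an $R\geq r$ such that the kernel of $\pi_j(\tau)$ on $\pi_jK^R$ maps to zero in $\pi_jK^r$. For $j=0$ one can take $R=2r+4$.
\end{enumerate}
In particular, $\tau$ induces an isomorphism
$$K^\infty_*\cong\pi_*\Per[\ell^{-1}]\otimes H_*(\GL(F);\Q).$$
\end{theorem}

\begin{proof}
By Lemma \ref{lem:K}, the inclusions $M^r_{2N}\to\mathcal S^r_{2N}$ followed by $\ell^{-N}\tau_{2N}$ give maps from $K(\W^r_{2N})$ to the target. They commute with stabilization up to homotopy, and so define $\tau$. We have an exact sequence of towers
$$H^{st}_{j+1}(\mathcal S^r/M^r)\to\pi_jK^r\to H^{st}_j(\mathcal S^r)\to H^{st}_j(\mathcal S^r/M^r).$$
By Corollary \ref{cor:stokes}, the third tower is constant and the middle map is $\pi_j(\tau)$. By Corollary \ref{cor:negligible}, the outer towers are pro-zero. A map from a constant tower to a pro-zero tower is zero, which proves (1). Pro-vanishing of the first tower gives (2).

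For $j=0$, the first term is a quotient of $H^{st}_0$ of the degree one term of $\mathcal S^r$. Its transition map from level $2r+4$ to level $r$ vanishes by \eqref{eq:sandwich} and Theorem \ref{thm:vanishing}, applied with $r+1$ in place of $r$. Here we use that $M^R_n\otimes V_n\to M^R_n\otimes_FV_n$ is surjective on coinvariants.
\end{proof}

\begin{remark}
The trace is compatible with multiplication by any density. So $K^\infty_0\cong\pi_0\Per[\ell^{-1}]$ is an isomorphism of rings, and the isomorphism of Theorem \ref{thm:main} is one of modules over this ring. Note that $K^\infty_0$ does not depend on $F$.
\end{remark}

\section{Applications}

Let $\Hmot$ be Ayoub's motivic Hopf algebra for the embedding $k\subset\C$. It is connective \cite[Corollaire 2.105]{AyoI}, and $\pi_0\Hmot$ is the ring of functions on the motivic Galois group, which agrees with that of Nori \cite{CG}. By \cite[\S2.3]{AyoI} and Lemma \ref{lem:betti}, the comparison of de Rham and Betti cohomology gives an isomorphism of graded algebras
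\begin{equation}\label{eq:hopf}
\big(\pi_*\Per[\pi^{-1}]\otimes_kk(i)\big)\otimes_k\C\ \cong\ \pi_*\Hmot\otimes\C,
\end{equation}
under which periods correspond to matrix coefficients. The next lemma shows that, once $\pi$ is inverted, nothing is lost by inverting $\ell$.

\begin{lemma}\label{lem:regular}
Multiplication by $\ell$ is injective on $\pi_*\Per[\pi^{-1}]$.
\end{lemma}

\begin{proof}
We use \eqref{eq:hopf}. Each $\pi_j\Hmot$ is a Hopf module over $\pi_0\Hmot$, and is therefore free. So it suffices to treat degree zero. There $\ell$ is a matrix coefficient of the Kummer motive $H^1(\mathbb G_m,\{1,2\})$. It is thus pulled back from the image $G'$ of the motivic Galois group in $\mathbb G_a\rtimes\mathbb G_m$. The group $G'$ surjects onto $\mathbb G_m$, so it is connected and $\mathcal O(G')\otimes\C$ is a domain. The function $\ell$ is non-zero, as its value at the identity is $\log2$. Since $\pi_0\Hmot$ is flat over its Hopf subalgebra $\mathcal O(G')$, the claim follows.
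\end{proof}

\subsection{Periods and Hilbert's third problem}\label{sec:hilbert}

In this subsection $k$ is the field of real algebraic numbers and $F=\Q$. The ring $\pi_0\Per[\pi^{-1}]\otimes_kk(i)$ is the ring of formal periods, and the period conjecture of Grothendieck and Kontsevich says that integration embeds it into $\C$, see \cite{AyoII}, \cite{HMS}. Equivalently, $\pi_0\Per[\pi^{-1}]\to\R$ should be injective. By Proposition \ref{prop:stokes}, every element of $\pi_0\Per$ is the formal integral $\tau_n(f)$ of a density $f$ of any prescribed differentiability.

\begin{corollary}\label{cor:relations}
Let $f\in M^{2r+4}_n$. The formal integral of $f$ vanishes in $\pi_0\Per[\ell^{-1}]$ if and only if, for some $a$ and $b$,
$$f\boxtimes\lambda^{\boxtimes a}\boxtimes\psi^{\boxtimes b}=\sum_i(g_if_i-f_i)$$
for finitely many densities $f_i\in M^r_{n+a+b}$ and invertible affine maps $g_i$ with rational coefficients.
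\end{corollary}

\begin{proof}
Such an identity gives $\ell^a\tau_n(f)=0$, by invariance of the trace. The converse is Theorem \ref{thm:main}(2) for $j=0$, applied to $f$ if $n$ is even and to $f\boxtimes\psi$ if $n$ is odd.
\end{proof}

Dividing the total mass of a measure on $\R^{2N}$ by $(\log2)^N$ defines a ring homomorphism $K^\infty_0\to\R$. Hilbert's third problem, in this setting, asks whether mass is a complete invariant.

\begin{corollary}
The period conjecture holds if and only if the mass $K^\infty_0[\pi^{-1}]\to\R$ is injective.
\end{corollary}

\begin{proof}
Theorem \ref{thm:main} identifies this map with the integration map on $\pi_0\Per[\pi^{-1},\ell^{-1}]$. By Lemma \ref{lem:regular}, it is injective if and only if integration is injective on $\pi_0\Per[\pi^{-1}]$.
\end{proof}

\subsection{Higher scissors congruence groups}\label{sec:higher}

Let $F\subset k$ be arbitrary again. Projecting onto the summand with $a=0$ in Theorem \ref{thm:intro} gives split surjections
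$$t_j:K^\infty_j\to H_j(\GL(F);K^\infty_0).$$
These are the traces to group homology associated, as in \cite{BGMMZ}, with the invariant measure given by formal integration. For instance,
$$K^\infty_1\cong(K^\infty_0\otimes_{\mathbb Z}F^\times)\oplus\pi_1\Per[\ell^{-1}].$$

\begin{corollary}
The following are equivalent.
\begin{enumerate}
\item Ayoub's conjecture holds for $k$, that is, $\pi_j\Hmot=0$ for all $j>0$.
\item For all $j$, the map $t_j$ is an isomorphism after inverting $\pi$.
\end{enumerate}
\end{corollary}

\begin{proof}
By Theorem \ref{thm:main}, condition (2) says that $\pi_a\Per[\pi^{-1},\ell^{-1}]=0$ for all $a>0$. By Lemma \ref{lem:regular} and \eqref{eq:hopf}, this is equivalent to (1).
\end{proof}

\subsection{Discontinuous densities}

Let $M^b_n$ be the group of bounded, compactly supported semialgebraic functions on $\R^n$, modulo those which vanish almost everywhere. It contains the indicator functions of all bounded semialgebraic sets. Define $\W^b_n$ and $K^b$ as before, with $M^b_n$ in place of $M^r_n$. In $\W^b_n$ one may cut along arbitrary semialgebraic hypersurfaces.

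\begin{corollary}\label{cor:bounded}
The map $K^\infty_*\to\pi_*K^b$ is split injective. Hence $\pi_*\Per[\ell^{-1}]\otimes H_*(\GL(F);\Q)$ is a direct summand of $\pi_*K^b$.
\end{corollary}

\begin{proof}
Lemma \ref{lem:K} holds for $M^b_n$ with the same proof, so it suffices to extend the trace. Let $\Omega^\bullet_\sharp$ be the termwise sheafification of $\Omega^\bullet$ for the topology generated by surjections. By Lemma \ref{lem:descent}, $|\Omega^\bullet_\sharp|\simeq\Per$.

Given $f\in M^b_n$, let $Z\subset S^n\times\R$ be the closure of its graph, with last coordinate $y$. The set $Z$ is compact, surjects onto $S^n$, and is the graph of a Nash function over a dense open subset of $\R^n$. The form $dx_1\cdots dx_n$ vanishes on every Nash manifold whose image in $\R^n$ has dimension less than $n$. It follows that $y\,dx_1\cdots dx_n\in\Omega^n(Z)$ is closed, and that its two pullbacks to $Z\times_{S^n}Z$ agree. So it defines a closed element of $\Omega^n_\sharp(S^n)$.

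By the same argument on common covers, this element depends only on the class of $f$, and the construction is linear, equivariant and compatible with products. For $f\in M^r_n$ it is the form used before. Pairing with $C_*(S^n,\infty)$ now extends $\tau$ to $K^b$, and Theorem \ref{thm:main} provides the splitting.
\end{proof}

\end{document}
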